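\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Finite index CMC hypersurfaces up to dimension eleven]
{Finite index constant mean curvature hypersurfaces\\
in space forms of dimension at most eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete noncompact immersed constant mean curvature
hypersurface of finite index in $\mathbb R^{n+1}$ is minimal if $n\le10$.
This answers do Carmo's question in $\mathbb R^8,\dots,\mathbb R^{11}$,
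where the stable Bernstein theorem is false. In the round sphere, complete
two-sided finite index CMC hypersurfaces are compact if $n\le10$, and
minimal ones are compact if $n\le11$. In hyperbolic space we lower the known
mean curvature thresholds for compactness for $3\le n\le6$, and we obtain
thresholds for $7\le n\le10$. No properness, embeddedness, curvature bound
or volume bound is assumed. All results follow from a local radius
estimate, proved with weights built from the heat flow.
\end{abstract}
\maketitle

\section{Introduction}

Let $M^n\to\bar M^{n+1}$ be a smooth two-sided immersion of a connected
manifold without boundary. Let $g$ be the induced metric, $\mathbf n$ the
unit normal and $A$ the second fundamental form. We assume that
$H=\frac1n\tr A$ is constant. Put
\[
 \mathcal Q(\phi)=\int_M|\nabla\phi|^2
 -\bigl(|A|^2+\overline{\Ric}(\mathbf n,\mathbf n)\bigr)\phi^2 .
\]
An open set $\Omega\subset M$ is \emph{stable} if $\mathcal Q\ge0$ on
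$C_c^\infty(\Omega)$, and hence on Lipschitz functions with compact support
in $\Omega$. The immersion is \emph{weakly stable} if $\mathcal Q\ge0$ on
compactly supported functions of mean zero. The index of $\mathcal Q$ on
$C_c^\infty(M)$ and its index on functions of mean zero differ by at most
one. So \emph{finite index} means the same in both conventions.

Do Carmo \cite{dC} asked whether a complete noncompact stable CMC
hypersurface of $\mathbb R^{n+1}$ must be minimal. The case $n=2$ of this
question and of its analogues in the other space forms is classical (see
\cite{dS,W}), and we assume $n\ge3$.

\subsection*{Previous results}
The answer is affirmative for $n=3,4$ by Cheng \cite{Ch} and
Elbert--Nelli--Rosenberg \cite{ENR}, and for $n=5$ by Chen--Hong--Li
\cite{CHL} and Miranda \cite{Mi}. Catino--Mastrolia--Roncoroni \cite{CMR}
excluded complete stable minimal hypersurfaces of $\mathbb S^{n+1}$ for
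$n\le5$.

The best result known to us for general immersions is due to Z.~Wang
\cite{W}. For $n\le6$ he proves that a complete finite index CMC
hypersurface is compact if it lies in $\mathbb S^{n+1}$, if it lies in
$\mathbb R^{n+1}$ and $H\ne0$, or if it lies in $\mathbb H^{n+1}$ and $H^2$
is at least the number in the last row of \eqref{tau}. His proof needs a
bound on $|A|$, which he obtains from the stable Bernstein theorem of
Hong--Li--Wang \cite{HLW}. That theorem fails for every $n\ge7$ \cite{HS}.

The results for $n\ge7$ known to us need extra hypotheses. Examples are
subexponential volume growth (Ilias--Nelli--Soret \cite{INS}) and, in
Euclidean space, proper embeddedness (Niu \cite{Ni}). In $\mathbb H^4$, Hong
\cite{Ho} obtained compactness for $H^2>1$ assuming finite topology.

\subsection*{New results}
Define $\tau_n$ by the following table.
\begin{equation}\label{tau}
\begin{array}{c|cccccccc}
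 n&3&4&5&6&7&8&9&10\\\hline
 \tau_n&1.0015&1.01&1.025&1.06&1.15&1.4&3&20\\
 \text{threshold in \cite{W}}&1.004&1.035&1.16&5/3&-&-&-&-
\end{array}
\end{equation}

\begin{theorem}\label{main}
A complete two-sided immersed CMC hypersurface $M^n$ of finite index is
compact in each of the following cases:
\begin{enumerate}
\item $\bar M=\mathbb R^{n+1}$, $3\le n\le10$ and $H\neq0$;
\item $\bar M=\mathbb S^{n+1}$, and either $3\le n\le10$, or $n=11$ and $H=0$;
\item $\bar M=\mathbb H^{n+1}(-1)$, $3\le n\le10$ and $H^2\ge\tau_n$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are new for $n\ge7$. Part (3) is new for every $n$ listed.

\begin{corollary}\label{weak}
In each case of Theorem~\ref{main}, a complete weakly stable CMC
hypersurface is a geodesic sphere, and there is no complete stable one.
\end{corollary}

We deduce these statements from a local estimate, which does not require
$\bar M$ to be a space form. For $c\in\mathbb R$, call $(n,c,H)$
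\emph{admissible} if either
\[
 3\le n\le10\ \text{ and }\ H^2+\tau_nc\ge0,
 \qquad\text{or}\qquad n=11,\ H=0,\ c\ge0 .
\]

\begin{theorem}[Radius estimate]\label{radius}
There is a universal constant $L>0$ with the following property. Let
$(n,c,H)$ be admissible, and let $M^n\to\bar M^{n+1}$ be a two-sided
immersion with constant mean curvature $H$ into a Riemannian manifold.
Suppose that an intrinsic ball $\mathcal B_R(o)\subset M$ is stable and has
compact closure, and that $|\sec_{\bar M}-c|\le R^{-2}$ at all points of its
image. Then
\[
 (H^2+c)R^2\le L .
\]
\end{theorem}

\begin{corollary}\label{general}
Let $(n,c,H)$ be admissible, with $H^2+c>0$ and
$|\sec_{\bar M}-c|\le(H^2+c)/(2L)$. Then every complete two-sided finite
index hypersurface of $\bar M$ with constant mean curvature $H$ is compact.
In particular this holds if $3\le n\le10$, $|\sec_{\bar M}|\le1$ and
$H^2\ge2L$.
\end{corollary}

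We do not settle do Carmo's question for $n\ge11$, and we do not claim that
the $\tau_n$ are optimal. By Gaia--Mazzeo--Miranda \cite{GMM}, the condition
in (3) cannot be weakened to $H^2>1$ for any $n\ge3$. For $n=6$, a stable
tube in \cite{W} and Theorem~\ref{main} place the optimal threshold between
$49/48$ and $1.06$.

\subsection*{Method}
In \cite{HLW,W}, the Bochner formula, the Simons identity, divergence-free
curvature tensors and stability are integrated against a Green function.
The use of the Simons identity goes back to \cite{SSY}. We use the same
geometric identities, with two changes.

First, we allow an arbitrary positive weight $G$, at the price of an error
$\int(\Delta G)^2/G$. For a time average of a solution of the heat equation,
this error has a bound independent of the geometry. This removes the need
for a curvature bound, and so for the stable Bernstein theorem.

Second, the algebraic inequality of \cite{W} is available only for $n\le6$,
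and we need a stronger one. We test stability with a single norm of
$|\nabla\log G|$, $|A-Hg|$ and $|H|$ that contains a mixed term
$|H|\,|A-Hg|$. The mixed term offsets the cubic term in the Simons identity.
For $n=10,11$ we also use the gain in the Cauchy--Schwarz inequality for the
gradient of a norm. The idea of using this gain is from \cite{HLW}.

\section{Pointwise preliminaries}\label{s:pre}

In Sections \ref{s:pre}--\ref{s:alg}, $(n,c,H)$ is admissible,
$\Omega\subset M$ is stable, and $\varepsilon\ge0$ is a constant such that
$|\sec_{\bar M}-c|\le\varepsilon$ along $\Omega$. Constants $C$, and those
implied by $O(\cdot)$, depend only on $n$. Thus the curvature tensor of
$\bar M$ differs by $O(\varepsilon)$ from that of constant curvature $c$.
Put
\begin{gather*}
 B=A-Hg,\qquad b=|B|,\qquad y=\sqrt{n(n-1)}\,|H|,\qquad
 \kappa=n(H^2+c),\qquad N=\frac n{n-1},\\
 T=B^2-\frac{b^2}ng-(n-2)HB .
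\end{gather*}
The tensors $B$ and $T$ are trace-free, and $y,\kappa$ are constants.
Admissibility gives
\begin{equation}\label{kappa}
 \kappa\ge\frac{1-\tau_n^{-1}}{n-1}\,y^2\quad(n\le10),
 \qquad\qquad \kappa\ge0=y\quad(n=11).
\end{equation}
We have $|A|^2+\overline{\Ric}(\mathbf n,\mathbf n)=b^2+\kappa+O(\varepsilon)$,
and the Gauss equation gives
\begin{equation}\label{gauss}
 \Ric=\frac{(n-1)\kappa-b^2}{n}\,g-T+O(\varepsilon).
\end{equation}

The following estimates are standard; compare \cite{SSY} and
\cite[Section~5]{W}.

\begin{lemma}\label{pointwise}
Let $\theta_+=\frac{n-2}{n}b(b+y)$ and
$\theta_-=\frac{b^2}n+\frac{(n-2)^2}{4n(n-1)}y^2$. Then:
\begin{enumerate}
\item $|T|^2\le N\theta_+^2$, and each eigenvalue $\theta$ of $T$ satisfies
$|\theta|\le\theta_+$ and $\theta\ge-\theta_-$;
\item $|nH\tr B^3|\le\frac{n-2}{n-1}\,yb^3$;
\item $|\nabla b|^2\le\frac n{n+2}|\nabla B|^2
+C\varepsilon(|\nabla B|+\varepsilon)$ almost everywhere.
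\end{enumerate}
\end{lemma}

\begin{proof}
Maximize $q=\sum\beta_i^4$ subject to $\sum\beta_i=0$ and $\sum\beta_i^2=1$.
By Lagrange multipliers, at a maximum the $\beta_i$ are roots of a cubic
$x^3-qx+\text{const}$. If three distinct values occur, their squares sum to
$2q$, so $q\le\frac12$. If two occur, with multiplicities $k$ and $n-k$, then
$q=\frac n{k(n-k)}-\frac3n$. In both cases $q\le\frac n{n-1}-\frac3n$. Hence
\[
 \Bigl|B^2-\frac{b^2}ng\Bigr|\le\frac{n-2}{\sqrt{n(n-1)}}\,b^2 .
\]
This gives $|T|\le\sqrt N\,\theta_+$. It also gives (2), because
$\tr B^3=\ip{B^2-\frac{b^2}ng}{B}$. Since $T$ is trace-free,
$N\theta^2\le|T|^2$. Moreover $\theta=\beta^2-(n-2)H\beta-b^2/n$ for an
eigenvalue $\beta$ of $B$. Minimizing in $\beta$ gives $\theta\ge-\theta_-$.

By the Codazzi equation, $\nabla B=\mathcal C+O(\varepsilon)$ with
$\mathcal C$ totally symmetric and trace-free. Work in an orthonormal
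eigenbasis of $B$. We have
$\mathcal C_{kkk}^2\le(n-1)\sum_{i\ne k}\mathcal C_{iik}^2$, so
\[
 |\mathcal C|^2\ge\sum_k\Bigl(\mathcal C_{kkk}^2
 +3\sum_{i\ne k}\mathcal C_{iik}^2\Bigr)
 \ge\frac{n+2}n\sum_{i,k}\mathcal C_{iik}^2 .
\]
Where $b>0$, Cauchy--Schwarz gives
$|\nabla b|^2\le\sum_{i,k}(\nabla_kB_{ii})^2$. On $\{b=0\}$ we have
$\nabla b=0$ almost everywhere. This proves (3).
\end{proof}

\section{Integral relations for an arbitrary weight}\label{s:rel}

This section and the next prove the following estimate.

\begin{proposition}\label{key}
For every smooth $G>0$ on $\Omega$ and every Lipschitz $\eta\ge0$ with
compact support in $\Omega$,
\[
 \int\eta^4|\nabla\log G|^4\,G
 \le C\int\Bigl(\eta^4\frac{(\Delta G)^2}{G}
 +\bigl(\varepsilon^2\eta^4+|\nabla\eta|^4\bigr)G\Bigr).
\]
\end{proposition}

Put $X=\nabla\log G$, $w=|X|$ and $\sigma=\Delta G/G$, so that
$\dv X=\sigma-w^2$. Define a symmetric trace-free tensor $Z$ by
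\begin{equation}\label{Z}
 \nabla X=Z+\frac{X\otimes X-w^2g}{n-1}+\frac\sigma n\,g .
\end{equation}
Let $\nu=X/w$ where $w>0$, and extend $\nu$ as a measurable unit vector
field. Then
\begin{equation}\label{gradw}
 \tfrac12\nabla w^2=\nabla_XX=ZX+\frac\sigma nX,\qquad
 \nabla w=Z\nu+\frac\sigma n\nu\quad\text{a.e.}
\end{equation}
The last formula also holds almost everywhere on $\{w=0\}$, because
$\nabla w$ and $\nabla X$, and hence $\sigma$ and $Z$, vanish almost
everywhere on that set.

\subsection*{Error terms}
Let $\|\cdot\|$ be the norm of $L^2(G\,dV)$, and put
\begin{gather*}
 \Lambda=|Z|+|\nabla B|+w^2+b^2+y^2,\qquad \delta=|\sigma|+\varepsilon,\\
 \Xi=\eta^2\delta+|\nabla\eta|^2,\qquad \Theta=\eta^2\Lambda+\Xi .
\end{gather*}
The functions $\Xi$ and $\Theta$ are bounded and have compact support. For a
function $U$, write
\[
 U\preceq0\quad\text{if}\quad
 \int\eta^4UG\le C\,\|\Xi\|^{1/2}\|\Theta\|^{3/2},
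\]
and write $U\simeq0$ if both $U\preceq0$ and $-U\preceq0$. By H\"older's
inequality,
\begin{equation}\label{holder}
 \int\Xi\,\Theta\,G\le\int\Xi^{1/2}\Theta^{3/2}G
 \le\|\Xi\|^{1/2}\|\Theta\|^{3/2}.
\end{equation}
Let $\dv_GY=G^{-1}\dv(GY)=\dv Y+\ip XY$. We use three rules.
\begin{itemize}
\item[(a)] If $|U|\le C\delta(\Lambda+\delta)$, then $U\simeq0$. Indeed,
$\eta^4|U|\le C\,\Xi\,\Theta$.
\item[(b)] If $Y$ is a locally Lipschitz vector field with
$|Y|\le C(\Lambda+\delta)^{3/2}$, then $\dv_GY\simeq0$. To see this,
integrate by parts and use $\eta^3|\nabla\eta||Y|\le C\,\Xi^{1/2}\Theta^{3/2}$.
\item[(c)] If $\Psi$ is a locally Lipschitz function with
$|\Psi|\le C\Lambda$, then $\ip{\nabla\Psi}X\simeq0$. Indeed,
$\ip{\nabla\Psi}X=\dv_G(\Psi X)-\sigma\Psi$.
\end{itemize}

\begin{lemma}\label{relations}
Let $S=b^2\bigl(b^2+\frac{n-2}{n-1}by-\kappa\bigr)$. Then
\begin{align}
 Z(X,X)&\simeq0,\label{E0}\\
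 E_1:=|Z|^2+\frac{w^4}{n-1}+\frac{(n-1)\kappa-b^2}n\,w^2-T(X,X)&\simeq0,\label{E1}\\
 E_2:=\ip TZ+N\,T(X,X)&\simeq0,\label{E2}\\
 |\nabla B|^2-S&\preceq0.\label{Sim}
\end{align}
\end{lemma}

\begin{proof}
Relation \eqref{E0} follows from (c) with $\Psi=w^2$, together with
\eqref{gradw} and (a).

The Bochner formula and $\dv X=\sigma-w^2$ give
\[
 \dv_G(\nabla_XX-\sigma X)
 =|\nabla X|^2+\Ric(X,X)-\tfrac12\ip{\nabla w^2}X-\sigma^2 .
\]
By \eqref{Z},
\[
 |\nabla X|^2=|Z|^2+\frac{2Z(X,X)+w^4}{n-1}+\frac{\sigma^2-2\sigma w^2}n .
\]
Now \eqref{gauss}, \eqref{E0} and (a)--(c) give \eqref{E1}.

By the contracted Bianchi identity, the tensor
\[
 E=-\Ric+\tfrac12\Scal\,g-\tfrac{(n-1)(n-2)}{2n}\kappa\,g
 =T-\tfrac{n-2}{2n}b^2g+O(\varepsilon)
\]
is divergence-free. Hence
\[
 \dv_G(EX)=\ip E{\nabla X+X\otimes X}
 =\Bigl\langle E,\ Z+N\Bigl(X\otimes X-\frac{w^2}ng\Bigr)
 +\frac\sigma ng\Bigr\rangle
 =E_2+O\bigl(\delta(\Lambda+\delta)\bigr).
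\]
Rules (a) and (b) give \eqref{E2}.

Finally let $Y_k=B_{ij}\nabla_iB_{jk}-B_{kj}\nabla_iB_{ij}$, summing over
repeated indices. Choose an orthonormal eigenbasis $e_i$ of $B$, with
eigenvalues $\beta_i$. Commuting derivatives gives
\[
 \dv Y=\nabla_kB_{ij}\nabla_iB_{jk}-|\dv B|^2
 +\sum_{i<j}\sec_M(e_i,e_j)(\beta_i-\beta_j)^2 .
\]
Here $\sec_M(e_i,e_j)=c+(H+\beta_i)(H+\beta_j)+O(\varepsilon)$. The Codazzi
equation gives $\nabla_iB_{jk}=\nabla_kB_{ij}+O(\varepsilon)$. Therefore
$\dv B=O(\varepsilon)$, $Y=\frac12\nabla b^2+O(\varepsilon b)$, and
\[
 \dv_GY=|\nabla B|^2+\kappa b^2+nH\tr B^3-b^4
 +\tfrac12\ip{\nabla b^2}X+O\bigl(\delta(\Lambda+\delta)\bigr).
\]
Rules (a)--(c) and Lemma~\ref{pointwise}(2) give \eqref{Sim}.
\end{proof}

\subsection*{The stability test}
Let $\gamma,\chi,\mu,\rho,\lambda$ be constants depending only on $n$, with
\begin{equation}\label{constraints}
 0<\gamma<1,\qquad \chi>0,\qquad \mu,\lambda\ge0,\qquad \mu^2\le\chi\rho .
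\end{equation}
They are chosen in Section~\ref{s:alg}. Put
\[
 \Phi=\chi b^2+2\mu by+\rho y^2,\qquad f=b+\frac\mu\chi y,\qquad
 \psi=2\lambda bf .
\]

\begin{lemma}\label{stab}
We have $E_3\preceq0$, where
\[
 E_3=\Bigl(b^2+\kappa-\frac{w^2}4\Bigr)(\gamma w^2+\Phi)
 -\frac{n\chi}{n+2}S-\gamma|Z\nu|^2-\psi Z(\nu,\nu)
 -\frac{\psi^2}{4\gamma}-\frac{\lambda^2}\chi b^2w^2 .
\]
\end{lemma}

\begin{proof}
Let $F=(\gamma w^2+\Phi)^{1/2}$. The difference $\Phi-\chi f^2$ is a
nonnegative constant. So $F$ is locally Lipschitz, $F^2\le C\Lambda$ and
$|\nabla F|\le C(\Lambda+\delta)$. Test stability with $\eta^2F\sqrt G$,
whose gradient is
\[
 \sqrt G\,\bigl(\eta^2(\nabla F+\tfrac12FX)+2\eta F\nabla\eta\bigr).
\]
The terms containing $\nabla\eta$ are controlled by \eqref{holder}. Also
$F\ip{\nabla F}X\simeq0$ by (c), and $\varepsilon F^2\simeq0$ by (a). Hence
\begin{equation}\label{stabF}
 \bigl(b^2+\kappa-\tfrac14w^2\bigr)F^2-|\nabla F|^2\preceq0 .
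\end{equation}
Since $X=w\nu$,
\[
 F\nabla F=\gamma w\nabla w+\chi f\nabla b
 =\gamma w\Bigl(\nabla w+\frac{\lambda bf}\gamma\nu\Bigr)
 +\chi f\Bigl(\nabla b-\frac{\lambda b}\chi X\Bigr).
\]
We have $\gamma w^2+\chi f^2\le F^2$, and $\nabla F=0$ almost everywhere on
$\{F=0\}$. So Cauchy--Schwarz and \eqref{gradw} give, almost everywhere,
\begin{align*}
 |\nabla F|^2
 &\le\gamma\Bigl|\nabla w+\frac\psi{2\gamma}\nu\Bigr|^2
 +\chi\Bigl|\nabla b-\frac{\lambda b}\chi X\Bigr|^2\\
 &=\gamma|Z\nu|^2+\psi Z(\nu,\nu)+\frac{\psi^2}{4\gamma}
 +\chi|\nabla b|^2-\lambda\ip{\nabla b^2}X+\frac{\lambda^2}\chi b^2w^2
 +O\bigl(\delta(\Lambda+\delta)\bigr).
\end{align*}
Insert this in \eqref{stabF}. By (c), $\ip{\nabla b^2}X\simeq0$. By
\eqref{Sim} and Lemma~\ref{pointwise}(3),
$|\nabla b|^2-\frac n{n+2}S\preceq0$. The lemma follows.
\end{proof}

\section{A positive combination}\label{s:alg}

Let $s>0$ be one more constant depending only on $n$. Put $D=N-\gamma$,
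$a=1/(1+s)$ and
\begin{equation}\label{P}
 P=E_1+\frac aNE_2-2Ds\,Z(X,X)+E_3 .
\end{equation}
By Lemmas \ref{relations} and \ref{stab}, $P\preceq0$. We now bound $P$ from
below pointwise. Define
\[
 j(\theta)=\frac{(a\theta-\psi)^2}{4D}
 +\frac{a^2}{4N}(\theta_+^2-\theta^2)+\frac{\psi^2}{4\gamma}.
\]

\begin{lemma}\label{reduce}
Suppose that $J\ge j(\theta_+)$. If $\lambda\ne0$, suppose also that
$J\ge j(-\theta_-)$. Then $P\ge Q_0w^4+Q_2w^2+Q_4$, where
\begin{align*}
 Q_0&=\frac1{n-1}-\frac\gamma4-Ds^2,\\
 Q_2&=\Bigl(\gamma-\frac1n-\frac{\lambda^2}\chi\Bigr)b^2
 +\Bigl(\gamma+\frac{n-1}n\Bigr)\kappa-\frac\Phi4-s\psi,\\
 Q_4&=(b^2+\kappa)\Phi
 -\frac{n\chi}{n+2}\,b^2\Bigl(b^2+\frac{n-2}{n-1}by-\kappa\Bigr)-J .
\end{align*}
\end{lemma}

\begin{proof}
Write $Z\nu=z\nu+v$ and $T\nu=\theta\nu+\xi$ with $v,\xi\perp\nu$. Let $Z'$
and $T'$ be the trace-free parts of the restrictions of $Z$ and $T$ to
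$\nu^\perp$. Then
\[
 \ip TZ=N\theta z+2\ip\xi v+\ip{T'}{Z'},
\]
and similarly for $|Z|^2$ and $|T|^2$. The terms of $P$ that contain $Z$ or
$T$ add up to
\[
 Dz^2+(a\theta-\psi-2Dsw^2)z+(2-\gamma)|v|^2+\frac{2a}N\ip\xi v
 +|Z'|^2+\frac aN\ip{T'}{Z'}+(a-1)\theta w^2 .
\]
Minimize over $z$, $v$ and $Z'$. The terms in $\theta w^2$ cancel, because
$as+a-1=0$. The minimum is $-Ds^2w^4-s\psi w^2-I(\nu)$, where
\[
 I(\nu)=\frac{(a\theta-\psi)^2}{4D}+\frac{a^2|\xi|^2}{N^2(2-\gamma)}
 +\frac{a^2|T'|^2}{4N^2}.
\]
Collecting the other terms of $P$, we see that it suffices to prove
$I(\nu)+\psi^2/(4\gamma)\le J$.

Substitute $|\xi|^2=|T\nu|^2-\theta^2$ and $|T'|^2=|T|^2-N\theta^2-2|\xi|^2$.
For fixed $T$ and $\psi$, this expresses $I$ as an affine function of
$\theta$ and $|T\nu|^2$, plus
\[
 \frac{a^2\gamma}{4N^2}\Bigl(\frac N{N-\gamma}-\frac2{2-\gamma}\Bigr)\theta^2 .
\]
The coefficient of $\theta^2$ is nonnegative since $N\le2$. In an eigenbasis
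of $T$, both $\theta$ and $|T\nu|^2$ are linear in
$(\nu_1^2,\dots,\nu_n^2)$. Thus $I$ is a convex function on a simplex, and
it attains its maximum when $\nu$ is an eigenvector of $T$.

For an eigenvector, $\xi=0$ and $|T'|^2\le N(\theta_+^2-\theta^2)$, so
$I+\psi^2/(4\gamma)\le j(\theta)$. The function $j$ is convex since $D<N$,
and it is even if $\lambda=0$. Lemma~\ref{pointwise}(1) now gives
$j(\theta)\le J$.
\end{proof}

\begin{lemma}\label{positive}
For $3\le n\le11$ the constants can be chosen so that
$w^4+b^4+y^4\le CP$.
\end{lemma}

\begin{proof}
All decimals below are exact rational numbers. Both $Q_2$ and $Q_4$ are
nondecreasing in $\kappa$. By \eqref{kappa}, for $n\le10$ we may therefore
replace $\kappa$ by $Ky^2$, for any $K\le(1-\tau_n^{-1})/(n-1)$.

\smallskip
\emph{Step 1: constants for $3\le n\le9$.}
Take $\lambda=0$, $J=\omega b^2(b+y)^2$, and the following values.
\[
\begin{array}{c|lllllll}
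 n&K&\gamma&s&\chi&\mu&\rho&\omega\\\hline
 3&0.0007&0.35&0.2&0.05&0.025&0.018&0.0168\\
 4&0.0033&0.3&0.2&0.135&0.073&0.05&0.0421\\
 5&0.006&0.3&0.15&0.28&0.147&0.085&0.0717\\
 6&0.0113&0.3&0.15&0.38&0.208&0.12&0.0934\\
 7&0.0217&0.3&0.15&0.51&0.277&0.155&0.1113\\
 8&0.04&0.32&0.15&0.65&0.353&0.2&0.1293\\
 9&0.083&0.35&0.15&0.82&0.442&0.24&0.1476
\end{array}
\]
Each row satisfies \eqref{constraints}, the condition on $K$, and
$\omega\ge(n-2)^2/\bigl(4n^2D(1+s)^2\bigr)$. The last inequality says that
$J\ge j(\theta_+)$. With these choices,
\begin{align*}
 Q_2&=\Bigl(\gamma-\frac1n-\frac\chi4\Bigr)b^2-\frac\mu2by
 +\Bigl(\Bigl(\gamma+\frac{n-1}n\Bigr)K-\frac\rho4\Bigr)y^2,\\
 Q_4&=\Bigl(\frac{2\chi}{n+2}-\omega\Bigr)b^4
 +\Bigl(2\mu-\frac{n(n-2)\chi}{(n+2)(n-1)}-2\omega\Bigr)b^3y\\
 &\qquad+\Bigl(\rho+\frac{2n+2}{n+2}\chi K-\omega\Bigr)b^2y^2
 +2\mu K\,by^3+\rho K\,y^4 .
\end{align*}

\smallskip
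\emph{Step 2: constants for $n=10$.}
Take
\[
 K=0.1055,\quad \gamma=\tfrac{13}{36},\quad s=\tfrac19,\quad
 \chi=0.825,\quad \mu=0.55\chi,\quad \rho=0.55^2\chi,\quad \lambda=0.05 .
\]
Then $D=\frac34$, $a=0.9$, $Q_0=\frac5{432}$, $f=b+0.55y$, $\Phi=\chi f^2$
and $\psi=0.1\,bf$. Also $a\theta_+=0.72\,b(b+y)$ and
$a\theta_-=0.09b^2+0.16y^2$. Thus
\begin{align*}
 j(\theta_+)&=\tfrac13b^2(0.62b+0.665y)^2+\tfrac9{1300}b^2f^2\\
 &\le0.1351b^4+0.283b^3y+0.15b^2y^2,\\
 j(-\theta_-)&=\tfrac13(0.19b^2+0.055by+0.16y^2)^2+\tfrac9{1300}b^2f^2\\
 &\qquad+\tfrac9{40}\bigl(0.72^2b^2(b+y)^2-(0.09b^2+0.16y^2)^2\bigr)\\
 &\le0.134b^4+0.248b^3y+0.134b^2y^2+0.006by^3+0.003y^4,
\end{align*}
where both inequalities hold coefficient by coefficient. We take
\[
 J=0.1351b^4+0.283b^3y+0.15b^2y^2+0.006by^3+0.003y^4 .
\]

\smallskip
\emph{Step 3: positivity for $3\le n\le10$.}
Substitute the constants and round each coefficient down. Since $b,y\ge0$,
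we obtain
\[
 Q_0\ge p,\qquad Q_2\ge q_0b^2+q_1by+q_2y^2,\qquad
 Q_4\ge\sum_{i=0}^4r_ib^{4-i}y^i,
\]
with the following values.
{\small
\[
\begin{array}{c|l|llr|lllll}
 n&p&q_0&q_1&q_2&r_0&r_1&r_2&r_3&r_4\\\hline
 3&0.366&0.004&-0.0125&-0.0038&0.0032&0.0014&0.0012&0.000035&0.0000126\\
 4&0.217&0.016&-0.0365&-0.0091&0.0029&0.0018&0.0086&0.00048&0.000165\\
 5&0.153&0.03&-0.0735&-0.0147&0.0083&0.0006&0.0161&0.00176&0.00051\\
 6&0.104&0.038&-0.104&-0.0172&0.0016&0.0012&0.0341&0.0047&0.00135\\
 7&0.072&0.029&-0.1385&-0.0137&0.002&0.0008&0.0633&0.012&0.0033\\
 8&0.044&0.032&-0.1765&-0.0022&0.0007&0.0016&0.1175&0.028&0.008\\
 9&0.02&0.0338&-0.221&0.0428&0.0014&0.0017&0.216&0.073&0.0199\\
 10&0.0115&0.0407&-0.233&0.0706&0.0024&0.013&0.259&0.0897&0.0233
\end{array}
\]
}
The numbers in the next table satisfy
\begin{gather}
 (q_1+\alpha_1)^2\le4q_0(q_2+\alpha_2),\label{check1}\\
 d_2\le r_2-\frac{\alpha_1^2}{4p},\qquad
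 d_3\le r_3-\frac{\alpha_1\alpha_2}{2p},\qquad
 d_4\le r_4-\frac{\alpha_2^2}{4p}.\label{check2}
\end{gather}
\[
\begin{array}{c|ll|rll}
 n&\alpha_1&\alpha_2&d_2&d_3&d_4\\\hline
 3&0.0125&0.0038&0.0010&-0.00003&0.000002\\
 4&0.0365&0.0091&0.0070&-0.0003&0.00006\\
 5&0.0735&0.0147&0.0072&-0.0018&0.00015\\
 6&0.104&0.0172&0.0080&-0.004&0.0006\\
 7&0.12&0.017&0.0130&-0.003&0.002\\
 8&0.125&0.023&0.0280&-0.005&0.004\\
 9&0.125&0.026&0.0200&-0.009&0.011\\
 10&0.115&0.015&-0.0290&\phantom{-}0.014&0.018
\end{array}
\]
By \eqref{check1}, $Q_2\ge-y(\alpha_1b+\alpha_2y)$. Completing the square in
$w^2$ and using \eqref{check2}, we get
\begin{equation}\label{final}
 P\ge p\Bigl(w^2-\frac{y(\alpha_1b+\alpha_2y)}{2p}\Bigr)^2+\Pi,
 \qquad
 \Pi=r_0b^4+r_1b^3y+y^2(d_2b^2+d_3by+d_4y^2).
\end{equation}

We claim that $\Pi>0$ for $b,y\ge0$ not both zero. For $n\le9$ this holds
because $r_0,r_1,d_2,d_4>0$ and $d_3^2<4d_2d_4$. For $n=10$,
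\[
 \Pi=0.0024b^4+0.013b^3y-0.029b^2y^2+0.014by^3+0.018y^4 .
\]
Here $0.013(b^3y+by^3)\ge0.026b^2y^2$ and $0.002(b^4+y^4)\ge0.004b^2y^2$, so
$\Pi\ge0.0004(b^4+y^4)$.

Thus the right side of \eqref{final} is a homogeneous quartic in $(w,b,y)$
that is positive on the closed positive octant minus the origin. By
compactness it is at least a positive multiple of $w^4+b^4+y^4$.

\smallskip
\emph{Step 4: $n=11$.}
Here $y=0$, and we may replace $\kappa$ by $0$. Take $\gamma=0.35$,
$s=\frac19$, $\chi=0.93$, $\mu=\rho=0$ and $\lambda=0.05$. Then $D=\frac34$,
$a=0.9$, $\psi=0.1b^2$, and
\[
 j(\theta_+)=\Bigl(\frac{49}{363}+\frac1{140}\Bigr)b^4,\qquad
 j(-\theta_-)=\Bigl(\frac4{363}+\frac{162}{1331}+\frac1{140}\Bigr)b^4 .
\]
Both are at most $J=0.1422b^4$. Lemma~\ref{reduce} gives
$P\ge0.003w^4+0.012b^2w^2+0.0008b^4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Since $P\preceq0$, Lemma~\ref{positive} gives $w^4+b^4+y^4\preceq0$. Because
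$\kappa\ge0$, we have
\[
 |Z|^2\le E_1+C(w^4+b^4+y^4),\qquad S\le C(b^4+y^4).
\]
So \eqref{E1} and \eqref{Sim} give $|Z|^2\preceq0$ and
$|\nabla B|^2\preceq0$. Hence $\Lambda^2\preceq0$. As $\Xi\le\Theta$, it
follows that
\[
 \|\Theta\|^2\le2\|\eta^2\Lambda\|^2+2\|\Xi\|^2
 \le C\|\Xi\|^{1/2}\|\Theta\|^{3/2}.
\]
Since $\|\Theta\|$ is finite, $\|\eta^2w^2\|\le\|\Theta\|\le C\|\Xi\|$.
Squaring proves the proposition.
\end{proof}

\section{Heat weights and proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{radius}]
The statement is scale invariant, so assume $R=1$. Then
Proposition~\ref{key} applies on $\Omega=\mathcal B_1(o)$ with
$\varepsilon=1$. Choose a Lipschitz function $0\le\eta\le1$ with $\eta=1$ on
$\mathcal B_{1/4}(o)$, $\eta=0$ outside $\mathcal B_{3/4}(o)$, and
$|\nabla\eta|\le2$.

There is a closed connected Riemannian manifold $\widehat M$ that contains
$(\Omega,g)$ as an open subset. If $M$ is closed, take $\widehat M=M$.
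Otherwise, double a smooth compact connected neighbourhood of
$\overline\Omega$ and extend the metric by a partition of unity. No estimate
below depends on the geometry of $\widehat M$. Extend $\eta$ by zero.

Let $u$ solve $\partial_tu=\Delta u$ on $\widehat M$, with smooth
nonnegative initial data of integral one supported in $\mathcal B_{1/4}(o)$.
For $t>0$, the function $u(\cdot,t)$ is smooth and positive and has integral
one. Fix, once and for all, $\varphi\in C_c^\infty((1,2))$ with
$\int\varphi^2=1$. Define
\[
 G_t=\int_1^2\varphi(r)^2\,u(\cdot,rt)\,dr,\qquad w_t=|\nabla\log G_t| .
\]
Then $G_t$ is smooth and positive, and $\int_{\widehat M}G_t=1$. Integration
by parts in $r$ gives
\[
 \Delta G_t=-\frac2t\int_1^2\varphi(r)\varphi'(r)\,u(\cdot,rt)\,dr .
\]
By Cauchy--Schwarz,
$(\Delta G_t)^2\le4t^{-2}G_t\int_1^2\varphi'(r)^2u(\cdot,rt)\,dr$. Therefore
\[
 \int_{\widehat M}\frac{(\Delta G_t)^2}{G_t}
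 \le\frac4{t^2}\int_1^2(\varphi')^2 .
\]
Proposition~\ref{key} now yields
\begin{equation}\label{fisher}
 \int\eta^4w_t^4\,G_t\le Ct^{-2}\qquad(0<t\le1).
\end{equation}

Next we show that a definite amount of mass stays in $\Omega$ for a definite
time. Put
\[
 m(t)=\int_{\widehat M}\eta^4\int_1^2\frac{\varphi(r)^2}r\,u(\cdot,rt)\,dr\,dV .
\]
Then $m$ is continuous on $[0,\infty)$, $m(0)\ge\frac12$, and
$m(t)\le\int\eta^4G_t$. For $0<t\le1$, H\"older's inequality and
\eqref{fisher} give
\[
 m'(t)=\int\eta^4\Delta G_t=-4\int\eta^3\ip{\nabla\eta}{\nabla G_t}
 \ge-8\int\eta\,w_tG_t\ge-Ct^{-1/2}.
\]
Hence there is $t_0\in(0,1]$, depending only on $n$, such that
$\int\eta^4G_{t_0}\ge\frac14$.

Finally, test stability with $\eta^2\sqrt{G_{t_0}}$. On $\Omega$ we have
$|A|^2+\overline{\Ric}(\mathbf n,\mathbf n)\ge\kappa-n$. Using
\eqref{fisher} again,
\[
 (\kappa-n)\int\eta^4G_{t_0}
 \le\int\Bigl(\tfrac12\eta^4w_{t_0}^2+8\eta^2|\nabla\eta|^2\Bigr)G_{t_0}
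 \le Ct_0^{-1}+32 .
\]
Thus $\kappa=n(H^2+c)$ is bounded above in terms of $n$. Only finitely many
$n$ occur, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{general}]
Finite index implies that $M$ is stable outside a compact set (compare
\cite{FC}). Otherwise there would be infinitely many test functions with
disjoint supports and $\mathcal Q<0$. If $M$ is complete and noncompact, it
therefore contains relatively compact stable balls of every radius. Take
$R^2=2L/(H^2+c)$. Then $|\sec_{\bar M}-c|\le R^{-2}$, and
Theorem~\ref{radius} gives $2L\le L$, a contradiction. The last assertion is
the case $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c$ be the curvature of the space form. In each case $(n,c,H)$ is
admissible and $H^2+c>0$. Apply Corollary~\ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{weak}]
A weakly stable hypersurface has index at most one, so it is compact by
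Theorem~\ref{main}. By \cite{BC,BCE}, a closed two-sided weakly stable CMC
hypersurface immersed in a simply connected space form is a geodesic sphere.
It is not stable, because $\mathcal Q(1)=-\int_M(b^2+\kappa)<0$.
\end{proof}

\end{document}
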